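\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\X}{\mathcal{X}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\bpa}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[Harmonic maps and Hermitian--Einstein metrics on open manifolds]{Existence and approximation of harmonic maps and Hermitian--Einstein metrics on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed manifold, equivariant harmonic maps and Hermitian--Einstein metrics exist only under a stability condition. We show that on an open manifold no condition is needed. Every continuous map from a connected noncompact Riemannian manifold to a complete manifold of nonpositive curvature is homotopic to a harmonic map, and every holomorphic vector bundle on a connected noncompact Hermitian manifold has a Hermitian--Einstein metric. This frees the existence statements of Schoen--Yau, Li--Tam, Ding--Wang, Simpson and Ni--Ren from their hypotheses at infinity. Both results come from a Runge approximation theorem, which extends the linear theorem of Lax and Malgrange to these two nonlinear systems.
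\end{abstract}

\maketitle

\section{Statement of results}

\subsection{Harmonic maps from open manifolds}
An \emph{open manifold} will mean a connected noncompact smooth manifold without boundary, of dimension at least $2$. Metrics on it are smooth but need not be complete.

Eells and Sampson \cite{ES} proved that a map between closed Riemannian manifolds can be deformed to a harmonic map if the target has nonpositive sectional curvature. For an open source, the same existence problem has been solved when the homotopy class contains a map satisfying a suitable global estimate. Schoen and Yau \cite{SY76} assume finite energy. Li and Tam \cite{LT} and Ding and Wang \cite{DiW} assume integral bounds on the tension field, and Jost and Zuo \cite{JZ} allow the energy to diverge in a controlled way on quasiprojective varieties. The more recent theorems of Benoist and Hulin \cite{BH2,BH3} and of Riestenberg and Smillie \cite{RS} apply to maps that are quasi-isometric near infinity, or coarse Lipschitz and stable. On punctured Riemann surfaces one can also prescribe poles of the Hopf differential, see \cite{Gup,LLX}.

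None of these hypotheses is available for a general homotopy class, already on a Riemann surface of infinite genus, and to our knowledge the problem has remained open in that generality. We settle it:

\begin{theorem}\label{thm_homotopy}
Let $M$ be an open Riemannian manifold and $N$ be a complete Riemannian manifold of nonpositive sectional curvature. Then every continuous map $M\to N$ is homotopic to a harmonic map.
\end{theorem}

In fact we prove an equivariant statement, with approximation. A compact set $K\subset M$ is called \emph{Runge} if no component of $M\setminus K$ is relatively compact. Let $X$ be a \emph{Hadamard manifold}, that is, a complete simply connected manifold of nonpositive sectional curvature. A homomorphism $\rho:\pi_1(M)\to\mathrm{Isom}(X)$ defines a flat bundle $\widetilde M\times_\rho X$, whose sections are the $\rho$-equivariant maps $\widetilde M\to X$.

\begin{theorem}\label{thm_harmonic}
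Let $M$ be an open Riemannian manifold, $X$ be a Hadamard manifold and $\rho:\pi_1(M)\to\mathrm{Isom}(X)$ be any homomorphism.
\begin{enumerate}
\item The bundle $\widetilde M\times_\rho X$ has a harmonic section over $M$.
\item If $u$ is a harmonic section defined near a Runge compact set $K$, then there are harmonic sections over $M$ converging smoothly to $u$ on a neighborhood of $K$.
\end{enumerate}
\end{theorem}

When $X=\R$ and $\rho$ is trivial, Part (2) is the theorem of Lax \cite{Lax} and Malgrange \cite{Mal} for the Laplacian. Nonlinear Runge theorems are known for instantons \cite{Don93}, pseudoholomorphic curves \cite{Gou} and minimal surfaces in $\R^n$ \cite{AFL}. We know of no earlier one for harmonic maps into general nonpositively curved targets.

\subsection{Hermitian--Einstein metrics}
Let $E$ be a holomorphic vector bundle over a Hermitian manifold $(M,\omega)$. For a Hermitian metric $H$ on $E$ with Chern curvature $F_H$, consider the equation
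\begin{equation}\label{eq_HE}
i\Lambda_\omega F_H=\lambda\,\Id .
\end{equation}
Solutions with constant $\lambda$ are the \emph{Hermitian--Einstein metrics}. On closed manifolds they exist exactly for polystable bundles \cite{Don85,UY,LY}. On open manifolds, the existence theorems of Simpson \cite{Sim}, Ni and Ren \cite{NR}, Zhang \cite{Zha} and Mochizuki \cite{Moc} restrict the geometry of $M$ at infinity. They also require an initial metric with controlled mean curvature, together with analytic stability or a potential-theoretic substitute for it. For existence, all these assumptions can be dropped:

\begin{theorem}\label{thm_HE}
Let $E$ be a holomorphic vector bundle over an open Hermitian manifold $(M,\omega)$, and let $\lambda$ be a smooth real function on $M$, for instance a constant.
\begin{enumerate}
\item Eq.\eqref{eq_HE} has a solution on $M$.
\item If $H$ is a solution defined near a Runge compact set $K$, then there are solutions on $M$ converging smoothly to $H$ on a neighborhood of $K$.
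\end{enumerate}
\end{theorem}

\subsection{Moving the error into an abelian model}\label{subsec_idea}
Our method has an analogue in Nie's work \cite[\S1.4, \S6.3]{Nie} on poles of cubic differentials. Following Dumas and Wolf \cite{DW}, he compares the flat connection of an affine sphere with that of an explicit model. Along certain rays the discrepancy between the two is not integrable. His observation is that the offending component lies in an abelian subalgebra. It can therefore be transferred to the model and integrated there by a quadrature. The new model diverges, but this does no harm, and only the integrable remainder has to be estimated.

We split the tension field in a similar way. The abelian models are the maps $\gamma\circ h$, where $\gamma$ is a geodesic of the fiber and $h$ is a real function. On such maps both equations reduce to a linear equation $Lh=0$, however large $h$ may be. To pass from a solution $u$ given near $K$ to a solution on a large compact domain $D$, we proceed in three steps.
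\begin{itemize}
\item We approximate $u$ on $K$ by a section which is constant on finitely many disjoint tubes, running from near $K$ to the outside of $D$, and which solves the equation off the tubes. Its only defect is a jump of the normal derivative along the boundaries of the tubes.
\item Up to an $L^1$-small remainder, this jump is a sum of pieces, each pointing in a single direction of the fiber. Every piece is given its own abelian model inside the tube. A scalar argument then pushes it out of $D$.
\item The resulting section may be enormous in the tubes, but its tension is small in $L^1(D)$. The maximum principle shows that the solution with the same boundary values is close to it on $K$.
\end{itemize}
The scalar argument in the second step is the duality argument of \cite{Lax,Mal}, and the third step is a Green's function comparison as in \cite{DiW}. The resemblance to \cite{Nie} lies in the splitting above; no theorem of that paper is invoked.

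\subsection{Consequences and limitations}
On a closed manifold, a flat vector bundle has a harmonic metric only if its holonomy is semisimple \cite{Don87,Cor}. In contrast:

\begin{corollary}\label{coro_flat}
Every flat real or complex vector bundle over an open Riemannian manifold has a harmonic metric.
\end{corollary}

In particular, on an open Riemann surface every representation of the fundamental group in $\mathrm{GL}(r,\C)$ comes from a solution of Hitchin's equations. Theorem \ref{thm_HE} gives:

\begin{corollary}\label{coro_stein}
On a connected Stein manifold of positive dimension with any K\"ahler metric, every smooth complex vector bundle carries a unitary Yang--Mills connection.
\end{corollary}

Global solutions are moreover very abundant:

\begin{corollary}\label{coro_dense}
In the setting of Theorem \ref{thm_harmonic} (resp. Theorem \ref{thm_HE}), every continuous section (resp. continuous Hermitian metric) is a limit of global solutions, for convergence in measure on compact sets.
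\end{corollary}

Unlike the works cited above, we obtain no bound on the solutions at infinity. Thus our results do not address the finer problem, studied in \cite{BH2,RS}, of finding a harmonic map at bounded distance from a given one.

The completeness of $N$ is needed in Theorem \ref{thm_homotopy}, since a harmonic map from $\C^*$ to a bounded planar annulus is constant. Theorem \ref{thm_HE} does not extend to all Higgs bundles, since the equation of conformal metrics of curvature $-1$ has no solution on $\C$; see \cite[Theorem 1.1]{Nie} and \cite{LM} for Higgs fields that do admit harmonic metrics on every open Riemann surface. We do not know whether Theorem \ref{thm_homotopy} holds without the curvature assumption.

\subsection*{Organization of the paper}
Chapter \ref{sec_equations} puts the two equations in a common form. In Chapter \ref{sec_global} we reduce all the results to two propositions on compact domains, which are proved in Chapters \ref{sec_tubes} and \ref{sec_absorb}. Appendix \ref{sec_top} contains two topological lemmas.

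\section{The two equations}\label{sec_equations}
In this chapter we set up a notation covering both equations and establish the properties that will be used. We fix an open manifold $M$. A \emph{domain} is a compact submanifold of codimension $0$ with smooth boundary, possibly disconnected. Each component of a domain has nonempty boundary, because $M$ is open. The interior of a set $A$ is denoted by $A^\circ$.

\subsection{Common notation}
In each of the following two settings we have a fiber bundle $\X\to M$ with contractible fibers, a complete distance $d$ on the fibers, and an operator $\tau$ assigning a vertical vector field to each smooth section. We also have a real scalar elliptic operator $L$ of order two, with positive definite leading coefficients and no zeroth order term.

\smallskip
\noindent\textbf{Setting (H).} Here $\X=\widetilde M\times_\rho X$ as in Theorem \ref{thm_harmonic}, $d$ is the distance of $X$, $\tau$ is the tension field and $L$ is the Laplace--Beltrami operator.

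\smallskip
\noindent\textbf{Setting (E).} Here $\X$ is the bundle of Hermitian inner products on the fibers of $E$, with $E$ and $\lambda$ as in Theorem \ref{thm_HE}. A vertical vector at $H$ is an $H$-self-adjoint endomorphism $A$. We let $|A|$ be its operator norm and put
$$
\exp_H(A)=H(e^A\cdot,\cdot),\qquad d(H,H')=\sup_{s\neq0}\Big|\log\frac{|s|^2_{H'}}{|s|^2_H}\Big|,
$$
$$
\tau(H)=\lambda\,\Id-i\Lambda_\omega F_H,\qquad L=i\Lambda_\omega\pa\bpa .
$$

A \emph{solution} is a smooth section $u$ with $\tau(u)=0$. Solutions on a domain are understood to be smooth up to the boundary. The linear Dirichlet problem for $L$ is uniquely solvable on every domain.

\subsection{Flat charts and abelian models}
\begin{definition}
In Setting (H), a \emph{flat chart} over an open set $U$ is a flat trivialization $\X|_U\cong U\times X$. In Setting (E), it is given by a holomorphic frame of $E|_U$ and a real function $\varphi$ with $L\varphi=-\lambda$. We then let $X$ be the space of positive Hermitian matrices, and identify $G:U\to X$ with the metric whose matrix in the frame is $e^\varphi G$.
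\end{definition}

For any $c\in X$, the map $\exp_c:T_cX\to X$ is a diffeomorphism. So a section can be written in a flat chart as $\exp_c(w)$, with $w:U\to T_cX$.

\begin{lemma}\label{lemma_chart}
\leavevmode
\begin{enumerate}
\item Every smoothly embedded compact arc in $M$ has a neighborhood carrying a flat chart.
\item In a flat chart we have
$$
\tau(\exp_c w)=(D\exp_c)_w\big(Lw+Q(x,w)(dw,dw)\big),
$$
where $Q(x,w)$ is a quadratic expression depending smoothly on $(x,w)$.
\item If $w=he$, where $e\in T_cX$ is a unit vector and $h$ is any smooth real function, then
\begin{equation}\label{eq_abelian}
|\tau(\exp_c(he))|=|Lh|.
\end{equation}
In particular, constant sections are solutions.
\end{enumerate}
\end{lemma}

\begin{proof}
In Setting (H), Part (1) holds on a simply connected neighborhood of the arc, and Part (2) is the coordinate expression of the tension field. Part (3) follows from $\tau(\gamma\circ h)=(Lh)\,\gamma'(h)$, valid for every geodesic $\gamma$.

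Consider Setting (E). An arc is totally real, so it has a basis of Stein neighborhoods (see \cite[Chapter 3]{For}). Choose a relatively compact one, $U$, inside a contractible neighborhood of the arc. Then $E|_U$ is topologically trivial. By Grauert's theorem \cite{Gra}, a topologically trivial holomorphic vector bundle on a Stein manifold is holomorphically trivial. We obtain $\varphi$ by solving a linear Dirichlet problem on a domain containing $U$. This proves Part (1).

In the chart, the contributions of $\lambda$ and $\varphi$ cancel and
$$
\tau(G)=-i\Lambda_\omega\bpa(G^{-1}\pa G).
$$
This is $G^{-1}LG$ plus terms quadratic in $dG$, which gives Part (2). If $G=c\,e^{hA}$ with $A$ a constant $c$-self-adjoint matrix, then $G^{-1}\pa G=A\,\pa h$, so $\tau(G)=(Lh)A$. The matrix $A$ is also $G$-self-adjoint, and in both cases its norm is its spectral radius. Part (3) follows.
\end{proof}

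\subsection{Analytic tools}

\subsubsection*{Comparison principle.} The next lemma is classical, compare \cite{SY79} and \cite[\S3]{Sim}. We include a proof of the form we need.

\begin{lemma}\label{lemma_comparison}
Let $\Omega\subset M$ be open and relatively compact. Let the sections $u,v$ and the function $\psi$ be continuous on $\overline\Omega$ and smooth in $\Omega$. If
$$
L\psi\leq-|\tau(u)|-|\tau(v)|\ \text{ in }\Omega,\qquad d(u,v)\leq\psi\ \text{ on }\pa\Omega,
$$
then $d(u,v)\leq\psi$ in $\Omega$.
\end{lemma}

\begin{proof}
We claim that near each $x_0\in\Omega$ there is a smooth function $b\leq d(u,v)$, with equality at $x_0$, such that $Lb\geq-|\tau(u)|-|\tau(v)|$ at $x_0$.

If $u(x_0)=v(x_0)$, take $b=0$. Otherwise, in Setting (H) take $b=d(u,v)$. The inequality then follows from the chain rule, as $d$ is smooth and convex on $X\times X$ off the diagonal and is $1$-Lipschitz in each variable.

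In Setting (E), recall that a nonvanishing holomorphic section $s$ of $E$ satisfies
$$
L\log|s|_H^2\geq\frac{H(\tau(H)s,s)}{|s|_H^2}-\lambda,
$$
with equality where the Chern covariant derivative of $s$ vanishes. After exchanging $u$ and $v$ if necessary, there is $s_0\in E_{x_0}$ with $d(u,v)=\log(|s_0|_v^2/|s_0|_u^2)$ at $x_0$. Extend $s_0$ to a local holomorphic section $s$ whose covariant derivative for the metric $u$ vanishes at $x_0$. Then $b=\log(|s|_v^2/|s|_u^2)$ proves the claim.

Now let $\psi_1\geq0$ solve $L\psi_1=-1$ on a domain containing $\overline\Omega$, and let $\eps>0$. If $d(u,v)-\psi-\eps\psi_1$ had a positive maximum, it would be attained at some $x_0\in\Omega$. The function $b-\psi-\eps\psi_1$ would have a local maximum at $x_0$, although $L(b-\psi-\eps\psi_1)\geq\eps$ there. This is impossible, and we conclude by letting $\eps\to0$.
\end{proof}

\subsubsection*{Dirichlet problem.} We use the following known result.

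\begin{theorem}[\cite{Ham,Don92,Zha}]\label{thm_dirichlet}
In either setting, every smooth section over the boundary of a domain $D$ extends to a solution on $D$.
\end{theorem}

In Setting (E) with $\lambda=0$, this is due to Donaldson \cite{Don92} for K\"ahler metrics and to Zhang \cite{Zha} for Hermitian metrics. The case of general $\lambda$ follows on multiplying by $e^\varphi$, where $L\varphi=-\lambda$ and $\varphi|_{\pa D}=0$.

In Setting (H) it is Hamilton's theorem \cite{Ham}, stated for sections instead of maps. The twisting makes no difference, as one sees from the variational proof. If $u,v$ are finite energy sections with the given boundary values and $w$ is their midpoint, then
$$
\mathcal E(w)\leq\tfrac12\mathcal E(u)+\tfrac12\mathcal E(v)-\tfrac14\int_D|\nabla d(u,v)|^2,
$$
where $\mathcal E(u)=\int_D|du|^2$. This inequality comes from a local one \cite[\S2.2]{KS}. By the Poincar\'e inequality, a minimizing sequence converges in $L^2$ to a minimizer. In a flat chart the minimizer is an energy minimizing map into $X$. It is locally bounded up to $\pa D$, its distance to a point being weakly subharmonic. It is then smooth up to $\pa D$ by the regularity theory of Schoen and Uhlenbeck \cite{SU1,SU2}, since $X$ carries a strictly convex function.

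\subsubsection*{Limits of solutions.} Uniform convergence is enough to pass to the limit:

\begin{lemma}\label{lemma_limit}
If solutions converge locally uniformly on an open set, then they converge smoothly on compact subsets and the limit is a solution.
\end{lemma}

\begin{proof}
Work on a small closed coordinate ball $B$ in a flat chart. By Lemma \ref{lemma_chart} (2) we have uniformly convergent maps $w_n$ with $Lw_n=-Q(x,w_n)(dw_n,dw_n)$. By elliptic regularity, it suffices to bound $\mathrm{dist}(x,\pa B)\,|dw_n(x)|$ uniformly.

Suppose the maximum of this function, attained at $x_n$, tends to infinity along a subsequence. Dilate the coordinates around $x_n$ by the factor $|dw_n(x_n)|$. For large $n$ we get maps on the unit ball whose gradients are at most $2$ and have norm $1$ at the origin, and which solve uniformly elliptic equations with bounded right-hand sides. By the $W^{2,p}$-estimates, a subsequence converges in $C^1$ near the origin to a nonconstant map. But the limit is constant, because the $w_n$ are equicontinuous.
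\end{proof}

\subsubsection*{Two linear estimates.} Let $D$ be a domain, $K\subset D^\circ$ be compact and $V$ be a neighborhood of $K$. The Poisson kernel of $L$ is bounded on $K\times\pa D$, and its Green's function is bounded on $K\times(D\setminus V)$. Hence there is a constant $C$ such that for smooth functions $\psi$ on $D$,
\begin{align}
\sup_K|\psi|&\leq C\|\psi\|_{L^1(\pa D)}&&\text{if }L\psi=0,\label{eq_poisson}\\
\sup_K|\psi|&\leq C\|L\psi\|_{L^1(D)}&&\text{if }\psi|_{\pa D}=0\text{ and }L\psi=0\text{ in }V.\label{eq_green}
\end{align}

\section{Approximation by global solutions}\label{sec_global}
The goal of this chapter is the following theorem, valid in both settings. We deduce it from two propositions whose proofs are postponed, and then derive the results of Chapter 1.

\begin{theorem}\label{thm_main}
Let $u$ be a solution defined near a Runge compact set $K\subset M$. Then there are solutions on $M$ converging smoothly to $u$ on a neighborhood of $K$.
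\end{theorem}

\subsection{Reduction to compact domains}
The two propositions are the first two steps described in Section \ref{subsec_idea}.

\begin{proposition}[\textbf{Solutions constant on tubes}]\label{prop_tubes}
Let $u$ be a solution on a Runge domain $D_0$. Let $K\subset D_0^\circ$ be a nonempty compact set, $D\supset D_0$ be a domain and $\eps>0$. Then there exist a domain $D'\supset D$, pairwise disjoint connected domains $Z_1,\dots,Z_k$ in $(D')^\circ\setminus K$ and a solution $v$ on $D'\setminus\bigcup_jZ_j^\circ$ such that:
\begin{enumerate}
\item no $Z_j$ is contained in $D$;
\item each $Z_j$ has a neighborhood carrying a flat chart in which $v|_{\pa Z_j}$ is constant;
\item $d(u,v)\leq\eps$ on $K$.
\end{enumerate}
\end{proposition}

\begin{proposition}[\textbf{Absorption}]\label{prop_absorb}
Let $D$ be a domain, and let $Z\not\subset D$ be a connected domain contained in an open set $U$ carrying a flat chart. Let $v$ be a section over $U\setminus Z^\circ$ which is smooth up to $\pa Z$ and constant on $\pa Z$. Then for every $\eps>0$, $v$ extends to a smooth section over $U$ satisfying
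$$
\int_{Z\cap D}|\tau(v)|<\eps .
$$
\end{proposition}

Together they allow us to enlarge the domain of a solution at the cost of a small error:

\begin{corollary}\label{coro_step}
Under the hypotheses of Proposition \ref{prop_tubes}, there is a solution $u'$ on $D$ with $d(u,u')\leq2\eps$ on $K$.
\end{corollary}

\begin{proof}
Take $v$ and $Z_1,\dots,Z_k$ from Proposition \ref{prop_tubes}. Fix a neighborhood $V$ of $K$ whose closure misses every $Z_j$, and let $C$ be the constant in \eqref{eq_green} for $D$, $K$ and $V$.

Apply Proposition \ref{prop_absorb} near each $Z_j$. This extends $v$ to a smooth section over $D'$ with
$$
\int_D|\tau(v)|<\eps/C,\qquad\tau(v)=0\text{ outside }\bigcup_jZ_j .
$$
We can therefore choose a smooth function $g\geq|\tau(v)|$ on $D$ which vanishes in $V$ and satisfies $\|g\|_{L^1(D)}\leq\eps/C$. Let $\psi$ solve $L\psi=-g$ with $\psi|_{\pa D}=0$.

Let $u'$ be a solution on $D$ equal to $v$ on $\pa D$, given by Theorem \ref{thm_dirichlet}. By Lemma \ref{lemma_comparison} we have $d(u',v)\leq\psi$ on $D$, and by \eqref{eq_green} we have $\psi\leq\eps$ on $K$. Since $d(u,v)\leq\eps$ on $K$, the corollary follows.
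\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
We may assume $K\neq\emptyset$, since otherwise we can replace $K$ by a point and $u$ by a constant section in a flat chart. By Lemma \ref{lemma_runge}, $u$ is a solution on a Runge domain $K_1$ containing $K$ in its interior. Let $K_0\subset K_1^\circ$ be a compact neighborhood of $K$. By the same lemma, we can continue with Runge domains $K_2,K_3,\dots$ exhausting $M$, such that $K_n\subset K_{n+1}^\circ$.

Fix $\eps>0$ and put $u_0=u$. Given a solution $u_n$ on $K_{n+1}$, Corollary \ref{coro_step} provides a solution $u_{n+1}$ on $K_{n+2}$ with
$$
d(u_n,u_{n+1})\leq2^{-n-1}\eps\quad\text{on }K_n .
$$
The fibers being complete, $(u_n)$ converges locally uniformly on $M$. By Lemma \ref{lemma_limit} the limit is a solution on $M$, and it is within distance $\eps$ of $u$ on $K_0$. As $\eps\to0$, these solutions converge to $u$ uniformly on $K_0$, hence smoothly on compact subsets of $K_0^\circ$.
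\end{proof}

\subsection{Proofs of the results of Chapter 1}
\begin{proof}[Proof of Theorems \ref{thm_homotopy}, \ref{thm_harmonic} and \ref{thm_HE}]
Part (2) of Theorems \ref{thm_harmonic} and \ref{thm_HE} is Theorem \ref{thm_main}. Part (1) is the case where $K$ is a point and $u$ is constant in a flat chart.

Given a continuous map $f:M\to N$, let $X$ be the universal cover of the component of $N$ containing $f(M)$, and let $\rho=f_*$. Theorem \ref{thm_harmonic} gives a $\rho$-equivariant harmonic map $\widetilde M\to X$. The geodesic homotopy joining it to the lift of $f$ is equivariant. So it descends to a harmonic map $M\to N$ homotopic to $f$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{coro_flat}, \ref{coro_stein} and \ref{coro_dense}]
Corollary \ref{coro_flat} is Theorem \ref{thm_harmonic} (1) for $X=\mathrm{GL}(r,\R)/\mathrm O(r)$ or $X=\mathrm{GL}(r,\C)/\mathrm U(r)$.

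A complex vector bundle on a Stein manifold has a holomorphic structure \cite{Gra}. On a K\"ahler manifold, the Chern connection of a Hermitian--Einstein metric is Yang--Mills. This gives Corollary \ref{coro_stein}.

Finally, let $f$ be a continuous section, $A\subset M$ be compact and $\eps>0$. Choose finitely many disjoint closed coordinate balls covering $A$ up to a set of measure less than $\eps$. Take them so small that on each of them, $f$ is within distance $\eps$ of a constant section in a flat chart. Their union $K$ has connected complement, so it is Runge. By Theorem \ref{thm_main}, some global solution is within distance $2\eps$ of $f$ on $K$. Corollary \ref{coro_dense} follows.
\end{proof}

\section{Solutions constant on tubes}\label{sec_tubes}
In this chapter we prove Proposition \ref{prop_tubes}. The bases of the tubes will cover nearly all of $\pa D_0$, and the constant on each tube will be a value of $u$ on its base. The behavior of $v$ outside $D_0$ is then felt on $K$ only through the narrow gaps between the bases.

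\begin{proof}[Proof of Proposition \ref{prop_tubes}]
\textbf{Step 1. Choose the constants.}
Lemma \ref{lemma_collar} gives an embedding $\iota:\pa D_0\times[-1,2]\to M$ such that
$$
\iota(x,0)=x,\qquad\iota^{-1}(D_0)=\pa D_0\times[-1,0],\qquad\iota(\{x\}\times[0,1])\not\subset D
$$
for every $x\in\pa D_0$. Fix a domain $D'$ whose interior contains $D$ and the image of $\iota$.

By Lemma \ref{lemma_chart} (1), each arc $\iota(\{x\}\times[-1,2])$ has a neighborhood carrying a flat chart. By compactness, we can fix finitely many flat charts and a finite open cover of $\pa D_0$ with the following property: for each member $O$ of the cover, one of the charts is defined near $\iota(\overline O\times[-1,2])$.

Take a smooth triangulation of $\pa D_0$ subordinate to this cover, with open top-dimensional simplices $F_1,\dots,F_k$. To each $F_j$ we attach one of the charts, defined near $\iota(\overline{F_j}\times[-1,2])$. Let $c_j$ be the section which is constant in this chart and agrees with $u$ at some point of $F_j$. If the triangulation is fine enough and $\delta\in(0,1)$ is small enough, uniform continuity gives
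\begin{equation}\label{eq_osc}
d(u,c_j)\leq\eps/2\quad\text{on }\iota(F_j\times[-\delta,0]).
\end{equation}
We also take $\delta$ so small that the pairwise disjoint open sets
$$
T_j:=\iota\big(F_j\times(-\delta,2)\big)
$$
do not meet $K$. All these choices are now fixed.

\smallskip
\textbf{Step 2. A bound independent of the tubes.}
Fix a smooth section $v_0$ over $D'$, which exists because the fibers are contractible. Let $Z_j\subset T_j$ be arbitrary domains. By Theorem \ref{thm_dirichlet}, there is a solution $v$ on $D'\setminus\bigcup_jZ_j^\circ$ with
$$
v=c_j\ \text{ on }\pa Z_j,\qquad v=v_0\ \text{ on }\pa D' .
$$
Let $\psi_0\geq0$ solve $L\psi_0=-\max_{D'}|\tau(v_0)|$ on $D'$ with zero boundary values. Lemma \ref{lemma_comparison} yields
$$
d(v,v_0)\leq\psi_0+\max_j\,\sup_{T_j}d(c_j,v_0).
$$
The right-hand side is bounded and does not involve the $Z_j$. Hence there is a constant $B$, \emph{independent of the choice of the $Z_j$}, such that
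\begin{equation}\label{eq_B}
d(u,v)\leq B\quad\text{on }D_0\setminus\bigcup_jZ_j^\circ .
\end{equation}

\textbf{Step 3. Narrow the gaps.}
The set $\bigcup_jF_j$ has full measure in $\pa D_0$. So there are smooth functions $b:\pa D_0\to[0,1]$ of arbitrarily small $L^1$-norm such that $1-b$ has compact support in $\bigcup_jF_j$. Let $\psi\geq0$ solve $L\psi=0$ on $D_0$ with $\psi=b$ on $\pa D_0$. By \eqref{eq_poisson}, we can choose $b$ so that
$$
B\psi\leq\eps/2\quad\text{on }K .
$$

For each $j$, pick a nonempty compact connected set $F_j'\subset F_j$ such that $b=1$ on $F_j\setminus F_j'$. Then pick a connected domain $Z_j$ with
$$
\iota(F_j'\times[0,1])\subset Z_j\subset T_j .
$$
Let $v$ be the solution from Step 2 for these $Z_j$. Properties (1) and (2) of the proposition hold by construction.

To check (3), consider the open set $\Omega=D_0^\circ\setminus\bigcup_jZ_j$, which contains $K$. At a point of $\pa\Omega$ lying on some $\pa Z_j$, we have $d(u,v)\leq\eps/2$ by \eqref{eq_osc}. Any other point of $\pa\Omega$ lies in $\pa D_0\setminus\bigcup_jF_j'$, where $\psi=1$ and \eqref{eq_B} applies. Thus
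$$
d(u,v)\leq\eps/2+B\psi\quad\text{on }\pa\Omega .
$$
By Lemma \ref{lemma_comparison} the same inequality holds in $\Omega$, so $d(u,v)\leq\eps$ on $K$.
\end{proof}

\section{Absorption of the error}\label{sec_absorb}
In this chapter we prove Proposition \ref{prop_absorb}, starting with the scalar statement that handles a single abelian direction.

\subsection{The scalar problem}
We use Aronszajn's unique continuation theorem \cite{Aro}: on a connected manifold, a solution of a scalar linear homogeneous second order elliptic equation with smooth real coefficients is zero if it vanishes on a nonempty open set.

\begin{lemma}\label{lemma_density}
Let $D\subset M$ be compact and let $P\subset M$ be a connected open set not contained in $D$. Then the restrictions of the functions $L\phi$, with $\phi\in C_c^\infty(P)$, are dense in $L^1(P\cap D)$.
\end{lemma}

\begin{proof}
Let $g\in L^\infty(P\cap D)$ annihilate all these functions, and extend $g$ by zero to $P$. Then $L^*g=0$ on $P$ in the sense of distributions, so $g$ is smooth. It vanishes on the nonempty open set $P\setminus D$, hence on $P$. The Hahn--Banach theorem gives the result.
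\end{proof}

The lemma gives no bound on $\phi$. None is needed, because \eqref{eq_abelian} is an exact identity for every function $h$.

\subsection{Proof of Proposition \ref{prop_absorb}}
We will use the fact that the compactly supported diffeomorphisms of a connected manifold of dimension at least $2$ act transitively on ordered $n$-tuples of distinct points, for every $n$.

\begin{proof}
Let $c\in X$ be the value of $v$ on $\pa Z$. Identify a collar of $\pa Z$ in $Z$ with $\pa Z\times[0,2\delta]$, with coordinates $(x,y)$, so that $\pa Z=\{y=0\}$. The set
$$
Z_\delta:=Z\setminus\{y\leq\delta\}
$$
is open and connected. Since $Z^\circ\setminus D\neq\emptyset$, we can take $\delta$ so small that $Z_\delta\not\subset D$.

Extend $v$ smoothly to the collar in an arbitrary way, and write the extension as $\exp_c(W)$. As $W$ vanishes on $\pa Z$, we have
$$
W(x,y)=y\,\kappa(x)+y^2R(x,y),
$$
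with $\kappa$ and $R$ smooth and $T_cX$-valued. The function $\kappa$ is the jump of the normal derivative that would occur if $v$ were extended by the constant $c$.

\smallskip
\textbf{Step 1. Split $\kappa$ into abelian pieces.}
Since $\kappa$ is continuous, it can be approximated arbitrarily well in $L^1(\pa Z)$ by functions of the form
$$
\widetilde\kappa=\sum_{i=1}^n\kappa_ie_i,\qquad\kappa_i\in C_c^\infty(G_i,\R),
$$
where $G_1,\dots,G_n$ are pairwise disjoint nonempty connected open subsets of $\pa Z$ and the $e_i\in T_cX$ are unit vectors. Indeed, take for $G_i$ the open top-dimensional simplices of a fine triangulation, replace $\kappa$ by a constant on each of them, and cut off near their boundaries.

Fix a smooth function $\chi$ with $\chi=1$ on $(-\infty,\frac12]$ and $\chi=0$ on $[\frac34,\infty)$. For $0<\eta<\delta/2$, define
$$
w:=\chi(y/\delta)\,y\,\widetilde\kappa+\chi(y/\eta)\,(W-y\,\widetilde\kappa)
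$$
on the collar, and $w:=0$ on the rest of $Z$. We have $w=W$ near $\pa Z$, so $\exp_c(w)$ is a smooth extension of $v$.

\smallskip
\textbf{Step 2. Estimate the remainder.}
On the layer $\{0\leq y\leq\eta\}$, setting $\theta(s)=s\chi(s)$, we can write
$$
w=y\,\widetilde\kappa+\eta\,\theta(y/\eta)\,(\kappa-\widetilde\kappa)+y^2\chi(y/\eta)R .
$$
For fixed $\widetilde\kappa$ and small $\eta$ we have $|w|\leq1$ on the layer. The derivatives of order one and two of the three terms are bounded there independently of $\eta$, with a single exception: the second $y$-derivative of the middle term, which equals $\eta^{-1}\theta''(y/\eta)(\kappa-\widetilde\kappa)$.

By Lemma \ref{lemma_chart} (2), there is a constant $C$, depending only on $Z$, $c$ and the chart, such that $|\tau(\exp_cw)|\leq C(|Lw|+|dw|^2)$ at all points of $Z$ where $|w|\leq1$. Integrating over the layer, we get
$$
\int_{\{y\leq\eta\}}|\tau(\exp_cw)|\leq C_1\|\kappa-\widetilde\kappa\|_{L^1(\pa Z)}+C_2\,\eta ,
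$$
where $C_1$ is independent of $\widetilde\kappa$ and $\eta$, and $C_2$ is independent of $\eta$. We choose first $\widetilde\kappa$ and then $\eta$ so that
\begin{equation}\label{eq_layer}
\int_{\{y\leq\eta\}}|\tau(\exp_cw)|<\eps/2 .
\end{equation}

\textbf{Step 3. Give each piece a way out of $D$.}
On $Z':=Z\setminus\{y\leq\eta\}$ we have
$$
w=\sum_{i=1}^nh_ie_i,\qquad h_i:=\chi(y/\delta)\,y\,\kappa_i(x),
$$
where $h_i$ is extended by zero beyond the collar. The support of $h_i$ in $Z'$ lies in $G_i\times(\eta,\delta)$.

Pick a point $p_i\in G_i\times(\delta,2\delta)$ for each $i$. There is a diffeomorphism $\Phi$ of $Z$, compactly supported in $Z_\delta$, which sends all the $p_i$ into the nonempty open set $Z_\delta\setminus D$. Put
$$
P_i:=\Phi\big(G_i\times(\eta,2\delta)\big)\subset Z' .
$$
These sets are open, connected and pairwise disjoint, and none of them is contained in $D$. Since $\Phi$ is the identity on $\{y\leq\delta\}$, the set $P_i$ contains the support of $h_i$ in $Z'$. Consequently $w=h_ie_i$ on $P_i$, and $w$ vanishes near every point of $Z'\setminus\bigcup_iP_i$.

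\smallskip
\textbf{Step 4. Solve the scalar problems.}
By Lemma \ref{lemma_density}, there are $\phi_i\in C_c^\infty(P_i)$ with
$$
\int_{P_i\cap D}|L(h_i+\phi_i)|<\frac{\eps}{2n}.
$$
We define the required extension on $Z$ by
$$
v:=\exp_c\Big(w+\sum_{i=1}^n\phi_ie_i\Big).
$$
It is smooth and agrees with $\exp_c(w)$ near the layer $\{y\leq\eta\}$. On $P_i$ it is the abelian model $\exp_c((h_i+\phi_i)e_i)$, so $|\tau(v)|=|L(h_i+\phi_i)|$ there by \eqref{eq_abelian}. Near all remaining points of $Z$ it is constant, so $\tau(v)=0$. Together with \eqref{eq_layer}, this gives $\int_{Z\cap D}|\tau(v)|<\eps$.
\end{proof}

\appendix

\section{Runge domains and long collars}\label{sec_top}
We prove here the two facts about an open manifold $M$ used in Chapters \ref{sec_global} and \ref{sec_tubes}. A \emph{hole} of a compact set is a relatively compact component of its complement. The complement of a domain has finitely many components, and the union of a domain with its holes is a Runge domain.

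\begin{lemma}\label{lemma_runge}
Every compact set lies in the interior of a Runge domain. If the compact set is Runge, the domain can be chosen inside any given open neighborhood of it.
\end{lemma}

\begin{proof}
The first assertion follows by filling holes. For the second, let $K$ be Runge and $O$ be an open neighborhood of $K$. Choose a domain $A\subset O$ with $K\subset A^\circ$. As $K$ is Runge, each hole of $A$ can be joined by a path in $M\setminus K$ to a component of $M\setminus A$ which is not a hole.

Let $Y$ be the union of $M\setminus A^\circ$ and these finitely many paths. Then $Y$ is closed, it is disjoint from $K$, and none of its components is compact. Choose a domain $A'\subset M\setminus Y$ containing $K$ in its interior. No hole of $A'$ meets $Y$, since it would then contain a component of $Y$. So the union of $A'$ with its holes is a Runge domain contained in $M\setminus Y\subset O$.
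\end{proof}

The next proof uses the classical device of pushing critical points towards infinity, compare \cite{Hir}.

\begin{lemma}\label{lemma_collar}
Let $D_0$ be a nonempty Runge domain and $D\supset D_0$ be a domain. Then there is an embedding $\iota:\pa D_0\times[-1,2]\to M$ such that $\iota(x,0)=x$, $\iota^{-1}(D_0)=\pa D_0\times[-1,0]$, and $\iota(\{x\}\times[0,1])\not\subset D$ for every $x\in\pa D_0$.
\end{lemma}

\begin{proof}
Choose a Morse function $f$ on $M$ which, near $\pa D_0$, is a collar coordinate vanishing on $\pa D_0$ and increasing outwards. Let $\Sigma$ be the set of its critical points outside $D_0$. This set is closed and discrete, so $\Sigma\cap D$ is finite.

Since $D_0$ is Runge and $\dim M\geq2$, no component of
$$
U:=M\setminus\big(D_0\cup(\Sigma\setminus D)\big)
$$
is contained in $D$. Hence some compactly supported diffeomorphism $\Phi$ of $U$ moves $\Sigma\cap D$ out of $D$. Replacing $f$ by $f\circ\Phi^{-1}$, we may assume that $f$ has no critical point in the compact set $D\setminus D_0^\circ$.

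Let $\xi$ be the gradient of $f$ for some Riemannian metric, multiplied by a compactly supported nonnegative function equal to $1$ near $D$. Let $\varphi_t$ be the flow of $\xi$. For $x\in\pa D_0$, the function $t\mapsto f(\varphi_t(x))$ is strictly increasing. So the orbit of $x$ meets $\pa D_0$ only at $t=0$, where it crosses transversally from $D_0$ to its complement. It follows that $(x,t)\mapsto\varphi_t(x)$ is an injective immersion of $\pa D_0\times\R$ into $M$, and that $\varphi_t(x)\in D_0$ exactly when $t\leq0$.

On $D\setminus D_0^\circ$, the function $f$ is bounded and $df(\xi)$ is bounded below by a positive constant. Thus there is $T>0$ such that no arc $\varphi_{[0,T]}(x)$ with $x\in\pa D_0$ is contained in $D$. The map $\iota(x,t)=\varphi_{Tt}(x)$ has the required properties.
\end{proof}

\end{document}
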